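# The Hole Probability for Hyperbolic Gaussian Analytic Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_L(r)$ be the probability that the hyperbolic Gaussian analytic function of intensity $L$ does not vanish in $\{|z|\le r\}$, and put $\delta=1-r^2$. For $0<L<1$, where $\log P_L(r)$ was known only up to a factor of two, we prove that as $r\to1$,
$$-\log P_L(r)=\delta^{-L}\Big((1-L)\log\frac1\delta+1+\log L+o(1)\Big).$$
For $L>1$ we determine $\log P_L(r)$ up to $o(1/\delta)$, and we find the explicit crossover function at $L=1$. The proofs rest on a monotonicity property of the hole probability which holds for every Gaussian Taylor series.

## 1. Introduction

The hyperbolic Gaussian analytic function of intensity $L>0$ is
$$F_L(z)=\sum_{k=0}^\infty \zeta_k a_kz^k,\qquad a_k^2=\frac{\Gamma(k+L)}{\Gamma(L)\,k!},$$
where the $\zeta_k$ are independent standard complex Gaussians. Its covariance is $(1-z\bar w)^{-L}$, and the law of its zero set is invariant under the automorphisms of the unit disk [HKPV]. Let $P_L(r)$ be the probability that $F_L$ has no zero in $\{|z|\le r\}$. We write
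$$p_L(r)=-\log P_L(r),\qquad \delta=1-r^2,$$
and let $r\to1$.

For Gaussian entire functions, hole probabilities were studied by Sodin and Tsirelson [ST] and by Nishry [N]. In the disk, Peres and Virág [PV] showed that the zeros of $F_1$ are determinantal, and deduced that $p_1(r)\sim\pi^2/(6\delta)$. The other intensities were treated by Buckley, Nishry, Peled and Sodin [BNPS], who proved
$$p_L(r)\sim\frac{(L-1)^2}{2\delta}\log^2\frac1\delta\qquad(L>1),$$
$$\frac{1-L}{2}-o(1)\le\frac{p_L(r)}{\delta^{-L}\log(1/\delta)}\le 1-L+o(1)\qquad(0<L<1).$$
To our knowledge, the asymptotics for $L<1$ have remained open since that work. Our main result determines them, together with the next term.

**Theorem 1.** *For $0<L<1$ there is $c=c(L)>0$ such that*
$$p_L(r)=\delta^{-L}\Big((1-L)\log\frac1\delta+1+\log L+O(\delta^c)\Big).$$

Two functions describe the remaining cases:
$$S(r)=\sum_{k\ge1}\log^+\big(a_k^2r^{2k}\big),\qquad \Psi(u)=\int_{-\infty}^u\frac{y\,dy}{1-e^{-y}}.$$
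The first is the function introduced in [N]. The second satisfies $\Psi(0)=\pi^2/6$, and
$$\Psi(u)=(1-u+o(1))e^u\quad(u\to-\infty),\qquad \Psi(u)=\frac{u^2}2+\frac{\pi^2}3+o(1)\quad(u\to+\infty).\tag{1.1}$$

**Theorem 2.** *For $L>1$,*
$$p_L(r)=S(r)+\frac{\pi^2/3+o(1)}{\delta}.$$

**Theorem 3.** *If $r\to1$ and $L\to1$ in such a way that $(L-1)\log\frac1\delta\to u\in\mathbb R$, then $\delta\,p_L(r)\to\Psi(u)$.*

The function $S$ comes from the idea of [N], which is to weigh each term of the series against the constant term. A significant term, one with $a_kr^k\ge1$, has to be suppressed. The price is $\log(a_k^2r^{2k})$, as one sees by discarding the exponential in the Gaussian density. The other terms cost almost nothing. In [N] the mean value property shows that this accounting is correct to leading order. In the disk its error is decisive, since $S(r)=0$ when $L\le1$.

Our next theorem gives exact inequalities that parallel this accounting. Call a sequence $v=(v_k)_{k\ge1}$ of non-negative numbers *admissible* if $\limsup v_k^{1/k}<1$. Let $P(v)$ be the probability that $\zeta_0+\sum_{k\ge1}\sqrt{v_k}\,\zeta_kz^k$ has no zero in the closed unit disk.

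**Theorem 4.** *For every $j\ge1$, the probability $P(v)$ is non-increasing in $v_j$, and $v_jP(v)$ is non-decreasing in $v_j$. The same is true when $\zeta_0$ is replaced by a constant $M>0$.*

The set of zero-free functions is not convex, so the first assertion does not follow from Anderson's inequality. We derive it from the mean value property and a theorem of Berndtsson [B2]. The use of such theorems for integrals over circled pseudoconvex sets goes back to [B1] and to Cordero-Erausquin [CE].

By Theorem 4, the error in the accounting of [N] decreases as any variance moves away from $1$. Comparison with an exactly solvable family then gives Theorems 2 and 3. For Theorem 1 we condition on a large constant term, as in [BNPS]. This is analogous to entropic repulsion [BDZ]. We show that the conditional hole probability is that of a Poisson process, up to a factor $1+O(\delta^c)$ in the exponent. Here Theorem 4 allows us to delete the long-range part of $F_L$.

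**Remark.** Theorem 4 implies that $P_L(r)$ is non-increasing in $L$. It also makes regularity of the coefficients unnecessary.

**Corollary 5.** *Let $b_0=1$, $b_k>0$ and $b_k^2/a_k^2\to\lambda\in(0,\infty)$. Minus the logarithm of the hole probability of $\sum\zeta_kb_kz^k$ is asymptotic to $\lambda(1-L)\delta^{-L}\log\frac1\delta$ if $L<1$, and to $\Psi(\log\lambda)/\delta$ if $L=1$.*

## 2. Preliminaries

### 2.1. Notation

We write $\overline{\mathbb D}$ for the closed unit disk. Positive constants $c,C$ may depend on $L$ and may vary from one occurrence to the next. Gaussian variables are complex, centered and rotation invariant. Zeros are counted with multiplicity.

For admissible $v$ and $M>0$, let $H_v(M)$ be the probability that $M+\sum_{k\ge1}\sqrt{v_k}\,\zeta_kz^k$ has no zero in $\overline{\mathbb D}$. Then
$$P(v)=\int_0^\infty H_v(\sqrt w)\,e^{-w}\,dw>0.\tag{2.1}$$
We put
$$p(v)=-\log P(v),\qquad S(v)=\sum_{k\ge1}\log^+v_k,\qquad D(v)=p(v)-S(v).$$
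For $v_k=a_k^2r^{2k}$ we have $p(v)=p_L(r)$ and $S(v)=S(r)$.

### 2.2. Quoted results

**Theorem A** ([B2, Theorem 1.1]). *Let $\Omega\subset\mathbb C_\tau\times\mathbb C^N_x$ be a pseudoconvex domain, and let $\varphi$ be plurisubharmonic in $\Omega$. Let $K_\tau$ be the Bergman kernel of the slice $\Omega_\tau$ with weight $e^{-\varphi(\tau,\cdot)}$. Then $\log K_\tau(x,x)$ is plurisubharmonic in $\Omega$, or identically $-\infty$.*

**Theorem B** ([PV, Theorem 2]). *The set of squared moduli of the zeros of $F_1$ has the law of $\{U_k^{1/k}\}_{k\ge1}$, where the $U_k$ are independent and uniform on $[0,1]$.*

**Theorem C** (Lovász local lemma, [AS, Lemma 5.1.1]). *Let $A_1,\dots,A_N$ be events. Suppose that each $A_j$ is independent of the family $\{A_i: i\notin\Gamma_j\cup\{j\}\}$, and that $\mathbb P(A_j)\le y_j\prod_{i\in\Gamma_j}(1-y_i)$ for some numbers $y_i\in[0,1)$. Then, with probability at least $\prod_j(1-y_j)$, none of the events occurs.*

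### 2.3. Gaussian estimates

The density of a Gaussian $\xi$ of any variance is at most $1/\pi$ outside the unit disk. Hence
$$\mathbb P(|M+\xi|\le t)\le t^2\qquad(M\ge2,\ 0<t\le1).\tag{2.2}$$

**Lemma 6.** *Let $E\subset\mathbb C^m$ be compact, $m\le2$, and let $E_\rho$ be its $\rho$-neighborhood. Let $f$ be a Gaussian analytic function on $E_\rho$ with variance at most $V$. For $t^2\ge V$,*
$$\mathbb P\big(\max_E|f|\ge t\big)\le C\,\frac{\operatorname{vol}E_\rho}{\rho^{2m}}\cdot\frac{t^2}{V}\,e^{-t^2/V}.$$

*Proof.* Let $\theta=1-V/t^2$. The function $\exp(\theta|f|^2/V)$ is subharmonic, so its maximum on $E$ is at most $C\rho^{-2m}$ times its integral over $E_\rho$. Its expectation at each point is at most $1/(1-\theta)$. Apply Markov's inequality. ∎

The next lemma is a case of the Edelman–Kostlan formula with non-zero mean [EK].

**Lemma 7.** *Let $f=\sum_{k\ge1}c_k\zeta_kz^k\not\equiv0$ and $V(s)=\sum |c_k|^2s^k$. Inside the disk of convergence, the expected number of zeros of $M+f$ in $\{|z|^2\le s\}$ is*
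$$\frac{sV'(s)}{V(s)}\,e^{-M^2/V(s)}.$$

*Proof.* Let $n(t)$ count the zeros in $\{|z|\le t\}$, and let $|z|^2=s$. Jensen's formula and averaging over the argument of $f(z)$ give
$$\int_0^{\sqrt s}\frac{\mathbb E\,n(t)}{t}\,dt=\mathbb E\log^+\frac{|f(z)|}{M}=\frac12\int_{M^2/V(s)}^\infty\frac{e^{-y}}y\,dy.$$
Differentiate in $s$. The resulting identity holds for every $s$, because $\mathbb E\,n$ is monotone and the formula is continuous. ∎

In particular, $M+f$ almost surely has no zero on a given circle. By Rouché's theorem, $H_v(M)$ and $P(v)$ are therefore the limits of the corresponding quantities for the truncations of $v$.

## 3. Comparison of Hole Probabilities

### 3.1. Proof of Theorem 4

By (2.1) it suffices to consider $H_v(M)$. Condition on all coefficients except the $j$-th. Then $v_j$ times the hole probability equals
$$\frac1\pi\int_Ee^{-|w|^2/v_j}\,dA(w),$$
where the set $E\subset\mathbb C$ does not depend on $v_j$. This is non-decreasing in $v_j$, which proves the second assertion.

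For the first assertion we may assume that $v_k=0$ for $k>N$, where $N\ge j$. For $(\tau,x)\in\mathbb C\times\mathbb C^N$ put
$$Q_{\tau,x}(z)=M+\tau x_jz^j+\sum_{k\ne j}\sqrt{v_k}\,x_kz^k.$$
Let $\Omega$ be the open set of $(\tau,x)$ for which $Q_{\tau,x}$ has no zero in $\overline{\mathbb D}$. The function
$$|\tau|^2+|x|^2+\max_{|z|\le1}\big(-\log|Q_{\tau,x}(z)|\big)$$
is a continuous plurisubharmonic exhaustion of $\Omega$. Thus $\Omega$ is pseudoconvex.

Each slice $\Omega_\tau$ contains $0$ and is mapped into itself by
$$x\mapsto w\cdot x=(wx_1,w^2x_2,\dots,w^Nx_N),\qquad|w|\le1.$$
In particular $\Omega$ is connected. Let $\gamma$ be the standard Gaussian measure on $\mathbb C^N$, and let $g\in L^2(\Omega_\tau,\gamma)$ be holomorphic. By the mean value property, the average of $g(w\cdot x)$ over $|w|=1$ is $g(0)$. These maps preserve $\gamma$, so
$$\int_{\Omega_\tau}g\,d\gamma=g(0)\,\gamma(\Omega_\tau).$$
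Hence the Bergman kernel of $L^2(\Omega_\tau,\gamma)$ satisfies $K_\tau(0,0)=1/\gamma(\Omega_\tau)$.

By Theorem A, $-\log\gamma(\Omega_\tau)$ is subharmonic in $\tau\in\mathbb C$. It depends only on $|\tau|$, so it is non-decreasing in $|\tau|$. Finally, $\gamma(\Omega_\tau)=H_v(M)$ when $v_j=|\tau|^2$. ∎

**Corollary 8.** *Let $v,v'$ be admissible.*

(a) *If $v_k\le v_k'$ for all $k$, then $H_v(M)\ge H_{v'}(M)$ and $p(v)\le p(v')$. In particular, $H_v(M)=H_{v/M^2}(1)$ is non-decreasing in $M$.*

(b) *If $v_k$ lies between $1$ and $v'_k$ for all $k$, then $D(v')\le D(v)$.*

(c) *If $v,v'$ are positive, then both $|p(v)-p(v')|$ and $|D(v)-D(v')|$ are at most $\sum_k|\log v_k-\log v_k'|$.*

*Proof.* As a function of $\log v_j$, the quantity $p$ has slope in $[0,1]$. Thus $D$ has slope in $[0,1]$ where $v_j<1$, and in $[-1,0]$ where $v_j>1$. Truncate both sequences, change one coordinate at a time, and pass to the limit. ∎

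### 3.2. Geometric variances

The zeros of the following family were studied by Katori and Shirai [KS]. For $\lambda=1$ the formula below is in [PV], and identity (3.1) is a form of the reconstruction theorem of that paper.

**Proposition 9.** *If $v_k=\lambda q^k$ with $\lambda>0$ and $0<q<1$, then*
$$P(v)=\prod_{k\ge1}\Big(1+\frac{\lambda q^k}{1-q^k}\Big)^{-1}.$$

*Proof.* Realize the $U_k$ of Theorem B on the same probability space as $F_1$, and put $w=|\zeta_0|^2$. Jensen's formula on the circle $|z|^2=s$ reads $\log w=J_s+\sum_kY_{k,s}$, where
$$J_s=\int_0^{2\pi}\log|F_1(\sqrt s\,e^{i\theta})|^2\,\frac{d\theta}{2\pi},\qquad Y_{k,s}=\min\Big(0,\ \frac{\log U_k}k-\log s\Big).$$

Let $s\to1$. The variance of the integrand in $J_s$ does not depend on $s$. The correlation coefficient of the values of $F_1$ at two distinct angles is $(1-s)/(1-se^{i(\theta-\theta')})$, which tends to $0$. By dominated convergence, $\operatorname{Var}J_s\to0$.

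The $Y_{k,s}$ are independent, satisfy $\operatorname{Var}Y_{k,s}\le k^{-2}$, and converge in $L^2$ to $k^{-1}\log U_k$. Subtracting expectations and passing to the limit, we obtain
$$\log w=\mathbb E\log w+\sum_{k\ge1}\frac{1+\log U_k}{k}.\tag{3.1}$$

Thus, for each $n$, the variable $w$ is the product of $\prod_{k\le n}U_k^{1/k}$ and a factor independent of $U_1,\dots,U_n$. For integers $m\ge0$ it follows that
$$\mathbb E\big[w^m;\ U_k>q^k\text{ for }k\le n\big]=\mathbb E[w^m]\prod_{k\le n}\frac{\int_{q^k}^1y^{m/k}dy}{\int_0^1y^{m/k}dy}=m!\prod_{k\le n}(1-q^{k+m}).$$
Let $\mathcal H$ be the event that $F_1$ has no zero in $\{|z|^2\le q\}$. Letting $n\to\infty$ gives
$$\mathbb E[w^m;\mathcal H]=m!\prod_{k>m}(1-q^k).$$

Multiplying all the non-constant terms by $\sqrt\lambda$ has the same effect on the zeros as dividing $\zeta_0$ by $\sqrt\lambda$. Hence $P(v)=\lambda\,\mathbb E[e^{(1-\lambda)w};\mathcal H]$. For $|1-\lambda|<1$, expand the exponential and use Euler's identity:
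$$P(v)=\lambda\prod_{k\ge1}(1-q^k)\sum_{m\ge0}\frac{(1-\lambda)^m}{(1-q)\cdots(1-q^m)}=\frac{\lambda\prod_{k\ge1}(1-q^k)}{\prod_{k\ge0}\big(1-(1-\lambda)q^k\big)}.$$
This is the stated product. Both the product and $\lambda\,\mathbb E[e^{(1-\lambda)w};\mathcal H]$ are analytic in $\operatorname{Re}\lambda>0$, so they agree for all $\lambda>0$. ∎

**Corollary 10.** *Let $v_k=e^{u-k\varepsilon}$ with $0<\varepsilon\le\frac12$. Then*
$$p(v)=\frac{\Psi(u)}{\varepsilon}+O\Big(|u|+\log\frac1\varepsilon\Big).$$
*If $\varepsilon\to0$, $u\to+\infty$ and $u=o(1/\varepsilon)$, then $\varepsilon D(v)\to\pi^2/3$.*

*Proof.* We have $p(v)=\sum_{k\ge1}\phi(k\varepsilon)$, where $\phi(y)=\log\big(1+e^u/(e^y-1)\big)$ is decreasing. The sum differs from $\varepsilon^{-1}\int_0^\infty\phi$ by at most $\varepsilon^{-1}\int_0^\varepsilon\phi=O(|u|+\log\frac1\varepsilon)$.

The integral $\int_0^\infty\phi$ tends to $0$ as $u\to-\infty$, and its derivative in $u$ is $u/(1-e^{-u})$. So it equals $\Psi(u)$. The last claim follows from (1.1), since $S(v)=u^2/(2\varepsilon)+O(u)$. ∎

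## 4. Upper Bound for $p_L(r)$ when $L<1$

In this section and the next, $0<L<1$ is fixed and $\delta$ is small. Let $G=F_L-\zeta_0$, and let $H(M)$ be the probability that $M+G$ has no zero in $r\overline{\mathbb D}$. Set $x_*=\log(L\delta^{L-1})$. We consider the values
$$M^2=x\delta^{-L},\qquad|x-x_*|\le\sqrt{\log(1/\delta)},\tag{4.1}$$
and write
$$\nu=\frac L\delta\,e^{-x}=\delta^{-L}e^{x_*-x}.$$
Thus $e^{-x}=\delta^{1-L+o(1)}$ and $\nu=\delta^{-L+o(1)}$. All estimates are uniform in the range (4.1).

**Proposition 11.** *In the range (4.1), $-\log H(M)\le(1+C\delta^c)\,\nu$.*

### 4.1. Splitting off the low frequencies

Let $\alpha>0$ be a small constant depending only on $L$. It is restricted in Lemmas 14 and 17. Put
$$K=\delta^{\alpha-1},\quad \ell=\delta^{1-2\alpha},\quad N=\lceil\delta^{3\alpha-1}\rceil,\quad r_0=1-\frac1K,\quad\rho=\delta^{1+\alpha}.$$
Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and let $c_k=a_k\chi(k/K)$.

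We realize $G$ as $g+h$, where $g$ and $h$ are independent Gaussian Taylor series whose $k$-th coefficients, $k\ge1$, have variances $c_k^2$ and $a_k^2-c_k^2$. The polynomial $h$ has degree at most $2K$. Since $a_k^2\le Ck^{L-1}$, its variance on $\overline{\mathbb D}$ is at most $CK^L=C\delta^{\alpha L-L}$.

It follows that the variance functions of both $G$ and $g$ satisfy
$$V(r^2)=\delta^{-L}\big(1+O(\delta^{\alpha L})\big),\qquad r^2V'(r^2)=L\delta^{-L-1}\big(1+O(\delta^{\alpha L})\big).$$
They also satisfy $V(r_0^2)\le K^L\le\delta^{\alpha L}M^2$ and $V'(r_0^2)\le\delta^{-2}$. Lemma 7 therefore gives, for $f=G$ and for $f=g$,
$$\mathbb E\,\#\{z\in r\overline{\mathbb D}:M+f(z)=0\}=(1+O(\delta^c))\nu,\qquad \mathbb E\,\#\{z\in r_0\overline{\mathbb D}:M+f(z)=0\}=O(\delta).\tag{4.2}$$

Let $W$ be complex white noise on the circle, with variance measure $d\phi/2\pi$. We may write
$$g(z)=\int\kappa(ze^{-i\phi})\,dW(\phi),\qquad\kappa(z)=\sum_kc_kz^k.$$
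For a closed arc $I$, let $I^+$ be its $\ell$-neighborhood, and define
$$g_I(z)=\int_{I^+}\kappa(ze^{-i\phi})\,dW(\phi),$$
$$T(I)=\{te^{i\theta}:0\le t\le r,\ \theta\in I\},\qquad B(I)=T(I)\cap\{|z|\ge r_0\}.$$
The functions $g_I$ are analytic in the unit disk. They are independent when the arcs $I^+$ have disjoint interiors.

If $|I|\le2\pi/N$, then the $2\delta$-neighborhood of $B(I)$ has area at most
$$C\delta^{2-4\alpha}=C\delta^{-6\alpha}\rho^2.\tag{4.3}$$
On the $\rho$-neighborhood of $r\overline{\mathbb D}$ we have $1-|z|^2\ge(1-o(1))\delta$.

**Lemma 12.** *For every arc $I$,*
$$\mathbb P\big(\max_{T(I)}|g-g_I|\ge\delta^{10}\big)\le\exp(-\delta^{-10}).$$

*Proof.* Extend $a_k$ to a function $a(s)$ of a real variable by its defining formula. For $s\ge1$ we have $a(s)\le1$, and the $m$-th derivative of $\log a(s)$ is $O_m(s^{-m})$ for $m\ge1$. So the $m$-th differences of $(c_k)$ are $O_m(K^{-m})$. These differences are the Taylor coefficients of $(1-z)^m\kappa(z)$, whence
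$$|\kappa(z)|\le\frac{C_m}{(K|1-z|)^m\,(1-|z|)}.$$
Let $z$ be within $\delta/4$ of $T(I)$, and let $\phi\notin I^+$. Then $1-|z|\ge\delta/4$ and $|1-ze^{-i\phi}|\ge c\ell$. Since $K\ell=\delta^{-\alpha}$, a large $m$ gives $|\kappa(ze^{-i\phi})|\le\delta^{20}$. Thus $g-g_I$ has variance at most $\delta^{40}$ on this neighborhood, and Lemma 6 applies. ∎

**Lemma 13.** *Let $f$ be $G$ or $g$, and let $\Gamma\subset r\overline{\mathbb D}$ be a curve of length at most $10$. Then*
$$\mathbb P\big(\min_\Gamma|M+f|\le2\delta^{10}\big)\le C\delta^8.$$

*Proof.* Within distance $\delta/4$ of $r\overline{\mathbb D}$, the variance of $f'$ is at most $C\delta^{-3}$. By Lemma 6, $|f'|\le\delta^{-2}$ on $r\overline{\mathbb D}$ outside an event of probability $\exp(-c/\delta)$.

Choose $C\delta^{-12}$ points spaced at most $\delta^{12}$ apart along $\Gamma$. When the bound on $f'$ holds, the event in the lemma forces $|M+f|\le3\delta^{10}$ at one of these points. Now use (2.2). ∎

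**Lemma 14.** *Let $\alpha<(1-L)/120$ and $|I|\le2\pi/N$. Then*
$$\mathbb P\big(\max_{r\overline{\mathbb D}}|h|\ge M/3\big)\le\delta,\qquad\mathbb P\big(\max_{T(I)}|g|\ge M/2\big)\le\delta^{(1-L)/5}.$$

*Proof.* The variance of $h$ near $r\overline{\mathbb D}$, and that of $g$ near $r_0\overline{\mathbb D}$, are at most $C\delta^{\alpha L}M^2$. By Lemma 6, the corresponding probabilities are smaller than any power of $\delta$.

On the $\rho$-neighborhood of $B(I)$, the variance of $g$ is at most $(1+o(1))\delta^{-L}$. Lemma 6 and (4.3) bound the remaining probability by
$$C\delta^{-6\alpha}x\,e^{-(1-o(1))x/4}=\delta^{(1-L)/4-6\alpha+o(1)}.\qquad∎$$

### 4.2. Proof of Proposition 11

Divide the circle into $N$ equal closed arcs $I_1,\dots,I_N$, and put
$$A_j=\Big\{\min_{T(I_j)}|M+h+g_{I_j}|\le\delta^{10}\Big\},\qquad\pi_j=\mathbb P(A_j\mid h).$$
By Lemma 12,
$$H(M)\ge\mathbb P(\text{no }A_j\text{ occurs})-N\exp(-\delta^{-10}).\tag{4.4}$$

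Let $\mathcal E$ be the event $\{\max_{r\overline{\mathbb D}}|h|<M/3\}$. By Lemmas 12 and 14, $\mathbb P(\mathcal E)\ge1-\delta$, and on $\mathcal E$ we have $\pi_j\le\pi_*:=2\delta^{(1-L)/5}$.

Given $h$, the event $A_j$ is independent of the family of all $A_i$ with $i\notin\{j-1,j,j+1\}$, indices being taken modulo $N$. Theorem C with $y_j=(1+8\pi_*)\pi_j$ shows that on $\mathcal E$,
$$\mathbb P(\text{no }A_j\text{ occurs}\mid h)\ge\exp\Big(-(1+C\pi_*)\sum_j\pi_j\Big).\tag{4.5}$$

Suppose that $A_j$ occurs and the exceptional event of Lemma 12 does not. Then $|M+G|\le2\delta^{10}$ somewhere in $T(I_j)$. By the minimum modulus principle, either $M+G$ vanishes in $T(I_j)$, or this inequality holds at a boundary point. Lemma 13, rotation invariance and (4.2) give
$$\mathbb E\sum_j\pi_j\le(1+C\delta^c)\nu+CN\delta^8\le(1+C\delta^c)\nu.$$

Average (4.5) over $\mathcal E$ and apply Jensen's inequality. We obtain
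$$\mathbb P(\text{no }A_j\text{ occurs})\ge(1-\delta)\exp\Big(-\frac{(1+C\delta^c)\nu}{1-\delta}\Big).$$
Since $\nu=\delta^{-L+o(1)}$, the proposition follows from (4.4). ∎

## 5. Lower Bound for $p_L(r)$ when $L<1$

**Proposition 15.** *In the range (4.1), $-\log H(M)\ge(1-C\delta^c)\,\nu$.*

Since $c_k\le a_k$, Corollary 8(a) gives
$$H(M)\le\mathbb P\big(M+g\text{ has no zero in }r\overline{\mathbb D}\big).\tag{5.1}$$
We may thus forget $h$ and look for zeros of $M+g$ in $N$ almost independent boxes.

Let $J_j$ be the arc $I_j$ with length $\ell$ removed from each end, and let $B_j=B(J_j)$. Denote by $n$ the number of zeros of $M+g$ in $B_1$. We have $N\ell=O(\delta^\alpha)$, so rotation invariance and (4.2) give
$$\mathbb E\,n=(1+O(\delta^c))\,\frac\nu N.\tag{5.2}$$

### 5.1. Two zeros in one box

**Lemma 16.** *There is $\gamma>0$, depending on $L$ but not on $\alpha$, such that*
$$\mathbb P(n\ge2)\le\delta^{-13\alpha}e^{-(1+\gamma)x}.$$

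*Proof.* Fix $\eta\in(0,1)$ with $(1-\eta)^2(1+L)>1$. A constant $d\in(0,1)$ is chosen below. Let $z,w\in B_1$ be two zeros of $M+g$, with $z=w$ allowed for a multiple zero.

*Case 1: $|z-w|\ge d\delta$.* The function $\frac12(g(z)+g(w))$ then takes the value $-M$ on the set
$$E=\{(z,w)\in B_1^2:|z-w|\ge d\delta\}.$$
Its variance is at most
$$\frac14\sum_ka_k^2|z^k+w^k|^2\le\frac14\Big((1-|z|^2)^{-L}+(1-|w|^2)^{-L}+2|1-z\bar w|^{-L}\Big).$$
Since $|1-z\bar w|^2=(1-|z|^2)(1-|w|^2)+|z-w|^2$, on $E_\rho$ this is at most
$$\Big(\frac{1+(1+d^2)^{-L/2}}2+o(1)\Big)\delta^{-L}.\tag{5.3}$$

*Case 2: $|z-w|<d\delta$.* Taylor's formula gives $|g'(z)|\le d\delta\max_{[z,w]}|g''|$. Put
$$\Lambda(z)=g(z)-\frac{\delta}{L+1}\,zg'(z).$$
As $g(z)=-M$, either $|\Lambda(z)|\ge(1-\eta)M$, or $\delta|g'(z)|\ge\eta M$. In the latter case $\delta^2|g''|\ge\eta M/d$ at a point of $r\overline{\mathbb D}$ within distance $\delta$ of $B_1$.

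For $s=(r+\rho)^2$, the sums $\sum a_k^2s^k$, $\sum ka_k^2s^k$ and $\sum k^2a_k^2s^k$ are asymptotic to $\delta^{-L}$, $L\delta^{-L-1}$ and $L(L+1)\delta^{-L-2}$, respectively. So on the $\rho$-neighborhood of $r\overline{\mathbb D}$, the variance of $\Lambda$ is at most
$$\sum_ka_k^2\Big(1-\frac{k\delta}{L+1}\Big)^2s^k=\Big(\frac1{L+1}+o(1)\Big)\delta^{-L}.\tag{5.4}$$
On the same set, the variance of $\delta^2g''$ is at most $C_0\delta^{-L}$, where $C_0$ depends only on $L$. Choose $d$ so that $\eta^2/(C_0d^2)\ge2$.

We have covered $\{n\ge2\}$ by three events of the type considered in Lemma 6. By (5.3), (5.4) and the choices of $\eta$ and $d$, in each of them we can take $t^2/V=(1+2\gamma)x$, with $\gamma=\gamma(L)>0$. By (4.3), the volume factor is at most $C\delta^{-12\alpha}$. The lemma follows. ∎

**Lemma 17.** *If also $\alpha<\gamma(1-L)/40$, then $\mathbb P(n\ge1)\ge(1-C\delta^c)\,\nu/N$.*

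*Proof.* Cover $B_1$ by $C\delta^{-4\alpha}$ disks of radius $\delta/8$ centered in $B_1$. By Jensen's formula, $\log2$ times the number of zeros in one of these disks is at most the mean of $\log|M+g|$ over the concentric circle of radius $\delta/4$, minus its value at the center.

At all the points involved, $g$ has variance at most $C\delta^{-L}$. Together with (2.2), this shows that $\log|M+g|$ has $L^m$ norm at most $C_m\log\frac1\delta$ at each of them. Hence $\|n\|_m\le\delta^{-5\alpha}$ for every fixed $m$ and small $\delta$.

Choose $m$ with $(1+\gamma)(1-1/m)\ge1+\gamma/2$. Hölder's inequality and Lemma 16 give
$$\mathbb E[n;\,n\ge2]\le\delta^{-18\alpha}e^{-(1+\gamma/2)x}\le\delta^ce^{-x}\le\delta^c\,\frac\nu N.$$
Now use $\mathbb P(n\ge1)\ge\mathbb E\,n-\mathbb E[n;\,n\ge2]$ and (5.2). ∎

### 5.2. Proof of Proposition 15

Let $E_j$ be the event that $M+g_{J_j}$ has a zero in $B_j$ and has modulus greater than $\delta^{10}$ on $\partial B_j$. Since $J_j^+=I_j$ up to endpoints, these events are independent. By rotation invariance they have the same probability.

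By Rouché's theorem, $E_1$ occurs if $n\ge1$, $|M+g|>2\delta^{10}$ on $\partial B_1$, and $|g-g_{J_1}|<\delta^{10}$ on $B_1$. Lemmas 12, 13 and 17 therefore give
$$\mathbb P(E_1)\ge(1-C\delta^c)\frac\nu N-C\delta^8.$$
Conversely, if $E_j$ occurs and $|g-g_{J_j}|<\delta^{10}$ on $B_j$, then $M+g$ has a zero in $B_j$. By (5.1) and Lemma 12,
$$H(M)\le\big(1-\mathbb P(E_1)\big)^N+N\exp(-\delta^{-10})\le\exp\big(-(1-C\delta^c)\nu\big).\qquad∎$$

## 6. Proofs of Theorems 1, 2 and 3

Throughout this section $\varepsilon=\log(1/r^2)$, so that $\varepsilon\sim\delta$.

### 6.1. Proof of Theorem 1

We treat $v_k=\lambda a_k^2r^{2k}$ for any fixed $\lambda>0$. By (2.1),
$$P(v)=\int_0^\infty H\big(\sqrt{w/\lambda}\big)\,e^{-w}\,dw.$$
Substitute $w=\lambda x\delta^{-L}$, and let $X=\sqrt{\log(1/\delta)}$. By Propositions 11 and 15, for $|x-x_*|\le X$ the integrand equals
$$\exp\Big(-\delta^{-L}\big[\lambda x+(1+O(\delta^c))\,e^{x_*-x}\big]\Big).$$
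For $\theta>0$, the minimum of $\lambda x+\theta e^{x_*-x}$ is $\lambda\big(x_*+1+\log(\theta/\lambda)\big)$. It is attained at $x=x_*+\log(\theta/\lambda)$.

This bounds the integrand from above throughout the range $|x-x_*|\le X$, whose length in $w$ is at most $1/\delta$. For a lower bound, integrate over a $w$-interval of length one starting at $x=x_*-\log\lambda$. Together these show that the range contributes
$$\exp\Big(-\lambda\delta^{-L}\big(x_*+1-\log\lambda+O(\delta^c)\big)\Big).$$

The range $x>x_*+X$ contributes at most $\exp(-\lambda\delta^{-L}(x_*+X))$. Since $H$ is non-decreasing by Corollary 8(a), the range $x<x_*-X$ contributes at most $\exp(-\frac12\delta^{-L}e^X)$. Both are negligible, because $X\to\infty$ and $e^X/x_*\to\infty$. Hence
$$p(v)=\lambda\delta^{-L}\Big((1-L)\log\frac1\delta+1+\log\frac L\lambda+O(\delta^c)\Big).\tag{6.1}$$
Theorem 1 is the case $\lambda=1$. ∎

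*Proof of Corollary 5.* Let $\lambda_1<\lambda<\lambda_2$. After changing finitely many $b_k$, we have $\lambda_1a_k^2\le b_k^2\le\lambda_2a_k^2$ for all $k\ge1$. By Corollary 8(c), this changes $p$ by a quantity bounded independently of $r$. Apply Corollary 8(a), with (6.1) if $L<1$ and with Corollary 10 if $L=1$. Then let $\lambda_1,\lambda_2\to\lambda$. ∎

### 6.2. Proof of Theorem 2

Let $L>1$ and
$$A(s)=\log\frac{\Gamma(s+L)}{\Gamma(L)\Gamma(s+1)}.$$
This function is concave, with $A(0)=0$ and $0\le A'(s)\le(L-1)/s$. Also $A(s)=(L-1)\log s+O(1)$ for $s\ge1$. For small $\varepsilon$, the function $t(s)=A(s)-\varepsilon s$ has a unique positive root $s_0$, and
$$\varepsilon s_0\sim(L-1)\log\frac1\varepsilon.$$
The variances $v_k=a_k^2r^{2k}$ satisfy
$$\log v_k=t(k)=\varepsilon(s_0-k)+A(k)-A(s_0).\tag{6.2}$$

For $0<\theta\le1$, define $v^\theta$ by $\log v_k^\theta=\theta\varepsilon(s_0-k)$. By Corollary 10,
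$$D(v^\theta)=\frac{\pi^2/3+o(1)}{\theta\varepsilon}.$$

By concavity, $t(k)$ has the sign of $s_0-k$. Since $A$ is increasing, (6.2) shows that $t(k)$ lies between $0$ and $\varepsilon(s_0-k)$. Corollary 8(b) gives $D(v)\ge D(v^1)$.

For the opposite inequality, fix $\theta<1$ and put $k_0=s_0/\log^3(1/\varepsilon)$. We claim that for small $\varepsilon$ and all $k\ge k_0$,
$$|A(k)-A(s_0)|\le(L-1)\Big|\log\frac k{s_0}\Big|\le(1-\theta)\,\varepsilon\,|s_0-k|.$$
For $k\ge s_0/2$, this holds because $|\log(k/s_0)|\le2|k-s_0|/s_0$ and $\varepsilon s_0\to\infty$. For $k_0\le k<s_0/2$, the middle expression is $O(\log\log\frac1\varepsilon)$, while the right side is at least $(1-\theta)\varepsilon s_0/2$.

By the claim and (6.2), $v_k^\theta$ lies between $1$ and $v_k$ for $k\ge k_0$. For $k<k_0$, replace $v_k$ by $v^\theta_k$. Both logarithms lie in $[0,\varepsilon s_0]$, so by Corollary 8(c) this changes $D$ by at most $k_0\varepsilon s_0=o(1/\varepsilon)$. Corollary 8(b) now gives
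$$D(v)\le D(v^\theta)+o(1/\varepsilon).$$
Letting $\theta\to1$ proves that $\varepsilon D(v)\to\pi^2/3$. ∎

### 6.3. Proof of Theorem 3

Put $\beta=L-1$ and $u'=\beta\log(1/\varepsilon)$, so that $\beta\to0$ and $u'\to u$. Uniformly in $k\ge1$ and $|\beta|\le\frac12$,
$$\log a_k^2=\sum_{j\le k}\log\Big(1+\frac\beta j\Big)=\beta\log k+O(|\beta|).$$
Hence $v_k=a_k^2r^{2k}$ satisfies
$$\big|\log v_k-(u'-k\varepsilon)\big|\le C|\beta|(1+k\varepsilon)+|\beta|\log^+\frac1{k\varepsilon},$$
with an absolute constant $C$.

The sum over $k$ of the last term is at most $|\beta|/\varepsilon$. By Corollary 8(c), we may therefore change $p$ by $o(1/\varepsilon)$ and assume that
$$u'-C|\beta|-k\varepsilon(1+C|\beta|)\le\log v_k\le u'+C|\beta|-k\varepsilon(1-C|\beta|)$$
for all $k$. By Corollary 10, both bounding sequences have $p=(\Psi(u)+o(1))/\varepsilon$. Corollary 8(a) completes the proof. ∎
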